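\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}
\hypersetup{colorlinks=true}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\diag}{\operatorname{diag}}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title[Sparse horospherical translates and pair correlation]{Sparse translates of horospherical orbits and the pair correlation of $\alpha n^2$}
\author{Claude}
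\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Rudnick and Sarnak that $\alpha n^2 \bmod 1$ has Poisson pair correlation for every diophantine $\alpha$, and in particular for every real algebraic irrational. More precisely, the pair correlation is Poisson if and only if $q^2\|q\alpha\|/\rho(q)^3\to\infty$, where $\rho(q)$ is the mean value of $\gcd(\cdot,q)$. The main step is an equidistribution theorem for Siegel transforms along a sparse subset of an expanding horosphere, valid in every dimension. Its proof uses no spectral gap. It combines a non-divergence estimate with a Margulis' inequality for the divisors of a random integer.
\end{abstract}

\maketitle

\section{Introduction}

Fix $r\ge1$, put $d=r+1$, and let $X=SL_d(\R)/SL_d(\Z)$ be the space of unimodular lattices in $\R^d$. Write
\[
a_{\log N}=\diag\bigl(N^{-1},N^{1/r},\dots,N^{1/r}\bigr),\qquad
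h_\xi=\begin{pmatrix}1&0\\ \xi&I_r\end{pmatrix}\quad(\xi\in\R^r).
\]
The matrices $h_\xi$ form the horospherical subgroup expanded by $a_{\log N}$. For $\alpha\in\R^r$ and a function $\phi$ on $X$ we consider the average
\begin{equation}\label{eq:average}
A_N\phi=\frac1N\sum_{m=1}^{N}\phi\bigl(a_{\log N}.h_{m\alpha}.\Z^d\bigr).
\end{equation}
It samples a closed horosphere of volume $N^d$ at only $N$ points.

\begin{defn}
The \emph{Siegel transform} of a bounded, compactly supported function $f$ on $\R^d$ is $\widetilde f(x)=\sum_{v\in x\setminus\{0\}}f(v)$, for $x\in X$.
\end{defn}

This function is usually unbounded, and by Siegel's formula its mean over $X$ is $\int f$. Our aim is to evaluate $A_N\widetilde f$ for an \emph{individual} $\alpha$, such as an algebraic one. The interest of the question comes from the following statistic.

\begin{defn}
The \emph{pair correlation measure} of the sequence $\alpha n^2 \bmod \Z^r$ is
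\[
R_N=\frac1N\sum_{1\le i\ne j\le N}\ \sum_{c\in\Z^r}\delta_{N^{1/r}((i^2-j^2)\alpha+c)} .
\]
The pair correlation is \emph{Poisson} if $R_N(\cU)\to\vol(\cU)$ for every bounded convex set $\cU\subset\R^r$.
\end{defn}

Let $\|\cdot\|$ denote the distance to the nearest integer vector. For $r=1$ the Poisson property says that, for all $s>0$,
\[
\frac1N\#\Bigl\{1\le i\neq j\le N:\ \|\alpha i^2-\alpha j^2\|\le \frac sN\Bigr\}\longrightarrow 2s .
\]
The sequence goes back to Berry and Tabor~\cite{berry-tabor}, as it describes the energy levels of the boxed oscillator in a window of unit length.

Rudnick and Sarnak~\cite{rudnick-sarnak} proved the Poisson property for almost every $\alpha\in\R$. They conjectured it whenever $\|q\alpha\|\gg_\eps q^{-1-\eps}$ for all $\eps>0$, and observed that it fails for very well approximable $\alpha$; see also~\cite{rsz}. Heath-Brown~\cite{heath-brown} gave an algorithm which constructs numbers with the Poisson property. For the numbers in the conjecture he obtained the value $2s+O(s^{7/8})$ for $s\ge 1$, which is an asymptotic formula when $s$ is large. Truelsen~\cite{truelsen} related the problem to a conjecture on divisors in arithmetic progressions. To our knowledge, the Poisson property was not known for any algebraic number.

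The link with~\eqref{eq:average} is due to Marklof and Str\"ombergsson~\cite{marklof-strombergsson}, who placed the points $m\alpha$, $m\le N$, on a closed horocycle of length $N^\nu$. They proved equidistribution for almost every $\alpha$. For explicit $\alpha$ they proved it in a range of $\nu$ which becomes $\nu<2$ under the Ramanujan conjecture. The pair correlation requires $\nu=2$.

Much more is known for continuous averages. There the cusp is controlled by the Margulis' inequalities of~\cite{emm98,eskin-margulis}, which together with Ratner's theorems lead to the pair correlation of flat tori~\cite{emm05,kmw}. Katz~\cite{katz} applies such an inequality to horospherical translates, in order to treat the orbits of lattices defined over number fields. We take up the same question for the sparse averages~\eqref{eq:average}, whose limits have no evident invariance.

\begin{defn}\label{def:dioph}
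We call $\alpha\in\R^r$ \emph{diophantine} if there are $c_0>0$ and $\kappa<2/(2r-1)$ such that $\|q\alpha\|\ge c_0q^{-\kappa}$ for all integers $q\ge1$.
\end{defn}

For $r=1$ this allows every irrationality exponent smaller than $3$. Throughout, $\gamma=1/(1000d)$.

\begin{thm}\label{thm:siegel}
Let $\alpha\in\R^r$ be diophantine, and let $f$ be the indicator function of a bounded convex subset of $\R^d$. Then
\[
A_N\widetilde f=\int_{\R^d} f+O_{\alpha,f}\bigl((\log N)^{-\gamma}\bigr).
\]
\end{thm}

The main application settles the conjecture of Rudnick and Sarnak, and identifies all the exceptional numbers. Put
\[
\rho(q)=\frac1q\sum_{m=1}^q\gcd(m,q)=\sum_{b\mid q}\frac{\varphi(b)}{b},
\]
so that $1\le\rho(q)\ll_\eps q^\eps$.

\begin{thm}\label{thm:main}
Let $\alpha\in\R$. The sequence $\alpha n^2\bmod 1$ has Poisson pair correlation if and only if
\begin{equation}\label{eq:criterion}
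\lim_{q\to\infty}\frac{q^2\,\|q\alpha\|}{\rho(q)^3}=\infty .
\end{equation}
\end{thm}

\begin{thm}\label{thm:rate}
Let $\alpha\in\R^r$ be diophantine. For every bounded convex $\cU\subset\R^r$,
\[
R_N(\cU)=\vol(\cU)+O_{\alpha,\cU}\bigl((\log N)^{-\gamma}\bigr).
\]
This applies whenever $1,\alpha_1,\dots,\alpha_r$ are algebraic and linearly independent over $\mathbb Q$. The implied constant is effective if these numbers form a basis of a number field, and also if $r=1$ and $\alpha$ is cubic.
\end{thm}

We do not prove that $A_N\phi$ converges for every continuous compactly supported $\phi$, and the method says nothing about higher correlations.

Here is the idea. We have to count factorizations $k=mn$, with $m,n\asymp N$, of the roughly $N$ integers $k\ll N^2$ for which $\|k\alpha\|\ll N^{-1/r}$. The geometry of numbers does this when $m$ is slightly smaller than $N$, as in~\cite{daniel,heath-brown}, and it just fails when $m\asymp N$. We show that the count hardly changes when the size of $m$ is lowered. A non-divergence estimate, used once for $m$ and once for $n$, discards the factorizations in which either factor has unusually few prime factors. The remaining integers $k$ have so many divisors that the logarithms of these divisors are, on average, evenly spread.

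The tools for the last step come from the theory of Hooley's $\Delta$-function~\cite{hooley}. Our Margulis' inequality is a form of the moment recursion used in~\cite{tenenbaum,hall-tenenbaum,koukoulopoulos-tao}, and the passage to a sparse set of integers follows the method of Erd\H os and Shiu, as in~\cite{nair-tenenbaum}. De la Bret\`eche and Tenenbaum~\cite{bt12,bt13} used cancellation in localized divisor sums twisted by a character to cross a similar borderline. In our problem there is no character, and a typical integer exhibits no cancellation. It is the restriction to integers with many divisors which produces the saving.

\section{Preliminaries}\label{sec:prelim}

We write $L=\log N$ and assume that $N$ is large. The letter $\eps$ denotes an arbitrarily small positive number, which may change from line to line. We fix $T\ge1$ and $0<\eta\le1/d$. Until the end of Proposition~\ref{prop:count}, implied constants depend at most on $r,\eta,T,\eps$, and they are effective. As usual $\tau(k)$ and $\omega(k)$ count the divisors and the prime divisors of $k$, and $e(x)=e^{2\pi ix}$.

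\subsection{Lattices}
Let $|\cdot|$ be the supremum norm, and let $\lambda_1\le\dots\le\lambda_d$ be the successive minima of a lattice $\Lambda'\subset\R^d$. By Minkowski's theorems, $\lambda_1^d\le\covol(\Lambda')\asymp\lambda_1\cdots\lambda_d$. Moreover $\Lambda'$ has a fundamental parallelepiped of diameter $O(\lambda_d)$, and
\begin{equation}\label{eq:points}
\#\{v\in\Lambda':|v|\le s\}\ll\prod_{i=1}^d\Bigl(1+\frac s{\lambda_i}\Bigr)\ll \frac{s^d}{\covol(\Lambda')}+1+\Bigl(\frac{s}{\lambda_1}\Bigr)^{r}.
\end{equation}
If $F$ is a $C^1$ function supported in $[-T,T]^d$, then
\begin{equation}\label{eq:riemann}
\sum_{v\in\Lambda'}F(v)=\frac{1}{\covol(\Lambda')}\int F+O\bigl(\|F\|_{C^1}(1+\lambda_1^{-r})\bigr).
\end{equation}
Indeed, if $\lambda_d\le1$, tiling by parallelepipeds bounds the error by a constant times $\|F\|_{C^1}\lambda_d/\covol(\Lambda')\ll \|F\|_{C^1}\lambda_1^{-r}$. If $\lambda_d>1$, then $1/\covol(\Lambda')\ll\lambda_1^{-r}$ and~\eqref{eq:points} suffices.

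The lattice attached to our problem is
\[
\Lambda=\bigl\{\bigl(k/N^2,\ N^{1/r}(k\alpha+c)\bigr):\ k\in\Z,\ c\in\Z^r\bigr\}.
\]
For $v=(v_0,\dots,v_r)\in\Lambda$ we write $k(v)=N^2|v_0|$. This integer is positive when $0<|v|\le T$. The sublattice
\[
\Lambda_m=\{v\in\Lambda: m\mid k(v)\}
\]
has covolume $m/N$. Until the end of Proposition~\ref{prop:count} we assume that
\begin{equation}\label{eq:H}
\lambda_1(\Lambda)\ge N^{-1/r+\eta}.
\end{equation}
If~\eqref{eq:H} fails, then $\|k\alpha\|\le N^{-2/r+\eta}$ for some $1\le k\le N^{2-1/r+\eta}$. Hence for diophantine $\alpha$ there is an $\eta$ such that~\eqref{eq:H} holds for all large $N$.

By a \emph{box} we mean a product of intervals $\cC\subset[-T,T]^d$ whose sides are all at least $N^{-\eta/2}$. We put $V=N\vol(\cC)$, so that $VN^{-\eta/2}\ge1$. From~\eqref{eq:H} we get $\lambda_d(\Lambda)\ll N^{-\eta}$, and since $m\Lambda\subset\Lambda_m$ also $\lambda_d(\Lambda_m)\ll mN^{-\eta}$. Tiling by parallelepipeds therefore gives
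\begin{equation}\label{eq:level}
\#\bigl(\Lambda_m\cap\cC\setminus\{0\}\bigr)=\frac Vm+O\bigl(VN^{-\eta/2}\bigr)\qquad(m\le N^{\eta/4}).
\end{equation}

\subsection{Divisors}
Besides the estimates of Chebyshev and Mertens, we use three standard results.
\begin{enumerate}
\item[(S1)] (Selberg's sieve, \cite[Chapter 6]{ik}.) Suppose that a finite sequence of integers has $Y/b+O(E)$ terms divisible by $b$, for each $b\le y^2$. Then it has $O(Y/\log y+y^2E)$ terms with no prime factor $\le y$.
\item[(S2)] (\cite[Chapter 0]{hall-tenenbaum}.) If $0\le w\le1$ is multiplicative, then
\[
\sum_{m\le M}w(m)\ll M\exp\Bigl(-\sum_{p\le M}\frac{1-w(p)}p\Bigr).
\]
\item[(S3)] (van der Corput, see~\cite{landreau}.) For each $\sigma>0$ there is a $C$ such that $\tau(k)^2\le C\sum_{b\mid k,\ b\le k^\sigma}\tau(b)^C$ for all $k\ge1$.
\end{enumerate}

Let $\cS(x,y)$ be the set of positive integers whose prime factors all lie in $(x,y]$, and let $\cS^\flat(x,y)$ consist of its squarefree elements. We fix the parameters
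\[
P=\exp(L^{1/10}),\qquad U=\frac{\log L}{\sqrt{\log\log L}},\qquad y=N^{1/U},\qquad \theta=\frac1{120}.
\]
Let $\omega^*(k)$ be the number of prime factors of $k$ in $(P,y]$, counted with multiplicity.

\begin{defn}
An integer $k\ge1$ is \emph{rich} if $2^{\omega^*(k)}\ge L$, and \emph{poor} if $2^{\omega^*(k)}<L^{1/2}$.
\end{defn}

If $mn$ is not rich, then $m$ or $n$ is poor. Poor integers are rare:
\begin{equation}\label{eq:poor}
\#\{m\le M:\ m\text{ is poor}\}\ll ML^{-2\theta}\qquad(M\ge y).
\end{equation}
To see this, let $w=(4/5)^{\omega^*}$. Since $\log(5/4)/\log4<0.161$, a poor $m$ has $w(m)\ge L^{-0.161}$. On the other hand $\sum_{P<p\le y}1/p=(0.9+o(1))\log L$, so (S2) gives $\sum_{m\le M}w(m)\ll ML^{-0.18+\eps}$. Finally $0.019>2\theta$.

The divisors of $k$ are recorded by the measure $\nu_k=\sum_{m\mid k}\delta_{\log m}$. Its concentration is Hooley's function
\[
\Delta(k)=\sup_{u\in\R}\nu_k\bigl((u,u+1]\bigr).
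\]
For coprime $a,b$ we have $\nu_{ab}=\nu_a*\nu_b$, and hence $\Delta(ab)\le\Delta(a)\tau(b)$. To measure the oscillation of $\nu_k$, let $K(u)=\frac12e^{-|u|}$. Its derivative $K'$ is odd, and $\|K'\|_1=1$.

\begin{defn}
Write $k=k_1k_2$ with $k_1\in\cS(1,P)$ and $k_2\in\cS(P,\infty)$. We set
\[
\nabla(k)=\|\nu_{k_1}*K'\|_1\,\Delta(k_2).
\]
\end{defn}

If $g$ is a $C^2$ function supported in an interval of length $1$, then
\begin{equation}\label{eq:nabla}
\Bigl|\sum_{m\mid k}g'(\log m)\Bigr|\le\|g-g''\|_\infty\,\nabla(k).
\end{equation}
Indeed, put $g_1(u)=g(-u)$. As $K-K''=\delta_0$, we have $g_1'=K'*(g_1-g_1'')$. Up to sign, the sum is therefore the value at $0$ of $(\nu_{k_1}*K')*(\nu_{k_2}*(g_1-g_1''))$. We bound the first factor in $L^1$ and the second in $L^\infty$.

All the arithmetic that we need is contained in the next statement.

\begin{lem}[Main Lemma]\label{lem:main}
For every box $\cC$,
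\begin{align}
\sum_{v\in\Lambda\cap\cC\setminus\{0\}}\Delta(k(v))&\ll VL^{\eps},\label{eq:main1}\\
\sum_{\substack{v\in\Lambda\cap\cC\setminus\{0\}\\ k(v)\text{ rich}}}\nabla(k(v))&\ll VL^{-\theta+\eps}.\label{eq:main2}
\end{align}
\end{lem}

The bound~\eqref{eq:main1} is of a known kind~\cite{tenenbaum,nair-tenenbaum}, and it will give non-divergence. The saving in~\eqref{eq:main2} will give equidistribution.

\section{Proof of Lemma~\ref{lem:main}}

We first estimate logarithmic averages of the two factors of $\nabla$, and then pass to the points of $\Lambda$.

\subsection{A Margulis' inequality for divisors}
Fix an integer $J\ge2$. Let $\nu$ be a nonempty finite sum of Dirac masses on $\R$, with repetitions allowed, and let $|\nu|$ be its total mass. Put
\[
D(u)=\nu\bigl((u,u+1]\bigr),\qquad M_j=\int_\R D(u)^j\,du,\qquad \Phi(\nu)=\Bigl(\frac{M_J}{|\nu|}\Bigr)^{1/(J-1)}.
\]
Since $M_1=|\nu|$ and $D$ takes integer values, $\Phi(\nu)\ge1=\Phi(\delta_0)$. For $u'\in[u-1,u]$ we have $D(u)\le D(u')+D(u'+1)$. Integrating over $u'$ gives
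\begin{equation}\label{eq:local}
D(u)^j\le2^{j-1}\int_{u-1}^{u+1}D(u')^j\,du'\qquad(j\ge1).
\end{equation}

\begin{lem}\label{lem:margulis}
Let $Z$ be a real random variable which lies in any given closed interval of length $1$ with probability at most $\beta$. Then
\[
\E\,\Phi(\nu+\nu*\delta_Z)\le\Phi(\nu)+3^J\beta\,|\nu|.
\]
\end{lem}

The mass doubles at each step. So the function $f(\nu)=\Phi(\nu)/|\nu|$ satisfies the Margulis' inequality $\E f(\nu+\nu*\delta_Z)\le\frac12f(\nu)+3^J\beta$.

\begin{proof}
By~\eqref{eq:local}, $\E\,D(u-Z)^j\le2^j\beta M_j$ for every $u$. H\"older's inequality for the probability measure $D(u)\,du/|\nu|$ gives $M_j\le|\nu|\Phi(\nu)^{j-1}$ for $1\le j\le J$. Therefore
\begin{align*}
\E\int\bigl(D(u)+D(u-Z)\bigr)^Jdu&\le2M_J+\sum_{j=1}^{J-1}\binom Jj2^j\beta M_jM_{J-j}\\
&\le2|\nu|\Phi(\nu)^{J-1}+3^J\beta|\nu|^2\Phi(\nu)^{J-2}.
\end{align*}
After division by $2|\nu|$, the right side is at most $(\Phi(\nu)+3^J\beta|\nu|)^{J-1}$. The lemma follows from Jensen's inequality.
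\end{proof}

\begin{cor}\label{cor:delta}
We have
\[
\sum_{a\in\cS(1,y)}\frac{\Delta(a)}a\ll L^{1+\eps},\qquad
\sum_{\substack{a\in\cS(P,y)\\ a\text{ rich}}}\frac{\Delta(a)}a\ll L^{4/5+\eps}.
\]
\end{cor}

\begin{proof}
Take $J\ge4/\eps$ and $x\in\{1,P\}$. We first show that
\begin{equation}\label{eq:Phi-sum}
\sum_{a\in\cS^\flat(x,y)}\frac{\Phi(\nu_a)-1}{a}\ll\frac{L\log L}{(\log 2x)^2}.
\end{equation}
Divide the primes in $(x,y]$ into the blocks $2^{j-1}<\log p\le2^j$. There are $O(\log L)$ nonempty blocks. Let $\sigma_j\ll1$ be the sum of $1/p$ over the $j$th one, and put $\sigma=\sum_j\sigma_j$.

We run a random walk which starts at $\nu=\delta_0$ and visits the nonempty blocks in increasing order. In block $j$ it makes $t_j$ steps, where $t_j$ is a Poisson variable of mean $\sigma_j$. A step picks a prime $p$ of the block with probability $1/(p\sigma_j)$ and replaces $\nu$ by $\nu+\nu*\delta_{\log p}$. All choices are independent.

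By Chebyshev's estimate, Lemma~\ref{lem:margulis} applies in block $j$ with $\beta_j\ll2^{-j}/\sigma_j$. The expected mass on entering the block is $\exp(\sum_{i<j}\sigma_i)\ll2^j/\log2x$, and $\E(2^{t_j}-1)=e^{\sigma_j}-1\ll\sigma_j$. So the block increases $\E\Phi$ by at most
\[
3^J\beta_j\,\E(2^{t_j}-1)\exp\Bigl(\sum_{i<j}\sigma_i\Bigr)\ll\frac1{\log2x}.
\]
At the end of the walk, then, $\E(\Phi-1)\ll\log L/\log 2x$.

The numbers of times that the various primes $p$ are picked are independent Poisson variables of mean $1/p$. For $a\in\cS^\flat(x,y)$, the walk thus picks exactly the primes of $a$, once each, with probability $e^{-\sigma}/a$. In that case it ends at $\nu_a$. Since $\Phi-1\ge0$ and $e^\sigma\ll L/\log2x$, we obtain~\eqref{eq:Phi-sum}.

By~\eqref{eq:local}, $\Delta(a)\le2\tau(a)^{1/J}\Phi(\nu_a)$. Separating the cases $\tau(a)\le L^4$ and $\tau(a)>L^4$, we get
\[
\Delta(a)\le2L^\eps\Phi(\nu_a)+L^{-4}\tau(a)^2 .
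\]
The last term contributes $O(1)$ to either sum. It remains to add to~\eqref{eq:Phi-sum} the sum of $1/a$. Over $\cS^\flat(1,y)$ this sum is $O(L)$. Over the rich elements of $\cS^\flat(P,y)$, which have $\tau(a)\ge L$, it is at most
\[
\frac1L\sum_{a\in\cS^\flat(P,y)}\frac{\tau(a)}a\ll\frac{L}{(\log P)^2}=L^{4/5}.
\]
This proves both bounds for squarefree $a$.

In general, write $a$ as the product of a squarefree number and a coprime squarefull number $b$. The first bound follows because $\sum\tau(b)/b$ converges over squarefull $b$. In the second sum, the integers divisible by the square of a prime $p>P$ contribute $O(L^2/P)$, as $\Delta\le\tau$.
\end{proof}

\subsection{Cancellation from the small primes}
The trivial bound for the next sum is $(\log P)^2$.

\begin{lem}\label{lem:cancel}
We have $\displaystyle\sum_{a\in\cS(1,P)}\frac{\|\nu_a*K'\|_1}{a}\ll(\log P)^{23/12}$.
\end{lem}

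\begin{proof}
Put $\ell=\log P$ and $\psi_a=\nu_a*K'$. For coprime $a,b$ we have $\|\psi_{ab}\|_1\le\tau(b)\|\psi_a\|_1$, so it is again enough to sum over squarefree $a$. On each of the two half-lines outside $[0,\log a]$, the function $\psi_a$ is a constant multiple of $e^{-|u|}$, and its $L^1$ norm there is $\sqrt2$ times its $L^2$ norm. Hence $\|\psi_a\|_1^2\le(\log a+4)\|\psi_a\|_2^2$. By the Cauchy--Schwarz inequality, the square of our sum is at most
\[
\sum_{a\in\cS^\flat(1,P)}\frac{(3/2)^{\omega(a)}(\log a+4)}{a}\ \cdot\sum_{a\in\cS^\flat(1,P)}\frac{(2/3)^{\omega(a)}\|\psi_a\|_2^2}{a}.
\]
The first factor is $O(\ell^{5/2})$ by Mertens' estimates. By Plancherel's theorem, the second equals
\[
\frac1{2\pi}\int_\R\frac{t^2}{(1+t^2)^2}\prod_{p\le P}\Bigl(1+\frac{2\,|1+p^{it}|^2}{3p}\Bigr)dt .
\]
Now $|1+p^{it}|^2=2+2\cos(t\log p)$, and uniformly in $t$,
\[
\exp\Bigl(\sum_{p\le P}\frac{\cos(t\log p)}p\Bigr)\asymp\bigl|\zeta(1+\ell^{-1}+it)\bigr|\ll\frac1{|t|}+\log(2+|t|).
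\]
So the product is $\ll\ell^{4/3}(|t|^{-1}+\log(2+|t|))^{4/3}$, and the integral is $O(\ell^{4/3})$. Finally $\frac12(\frac52+\frac43)=\frac{23}{12}$.
\end{proof}

\subsection{Passage to lattice points}

\begin{lem}\label{lem:transfer}
Let $0\le\Psi\le\tau$ be an arithmetic function with $\Psi(ab)\le\Psi(a)\tau(b)$ for all $a\in\cS(1,y)$ and $b\in\cS(y,\infty)$. Then for every box $\cC$,
\[
\sum_{v\in\Lambda\cap\cC\setminus\{0\}}\Psi(k(v))\ll VL^{-1+\eps}\Bigl(1+\sum_{a\in\cS(1,y)}\frac{\Psi(a)}a\Bigr).
\]
\end{lem}

\begin{proof}
Factor $k(v)=ab$ as in the statement, and put $Q=N^{\eta/8}$. Since $k(v)\le N^3$, we have $\tau(b)\le2^{3U}\ll L^\eps$. For a given $a\le Q$, apply (S1) to the integers $k(v)/a$ with $v\in\Lambda_a\cap\cC\setminus\{0\}$. By~\eqref{eq:level}, the number of $v$ with this value of $a$ is
\[
\ll\frac V{a\log y}+y^2VN^{-\eta/2}\ll\frac{VL^{-1+\eps}}a .
\]
This accounts for the terms with $a\le Q$.

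If $a>Q$, then $k(v)$ has a divisor in $\cS(1,y)\cap(Q,Qy]$. Put $B=\frac12\log\log L$ and $\sigma=B/\log y$. By~\eqref{eq:level}, the number of such $v$ is
\[
\ll VQ^{-\sigma}\prod_{p\le y}(1-p^{\sigma-1})^{-1}\ll VL\exp\bigl(-\eta BU/8+O(e^B)\bigr),
\]
where we used $p^\sigma\le1+e^B\log p/\log y$. Since $BU/\log L\to\infty$ and $e^B=\sqrt{\log L}$, this is $V$ times a quantity smaller than any fixed power of $1/L$. By (S3) and~\eqref{eq:level} we also have $\sum_v\tau(k(v))^2\ll VL^{O(1)}$. The Cauchy--Schwarz inequality shows that the terms with $a>Q$ contribute $O(V/L)$.
\end{proof}

We can now prove Lemma~\ref{lem:main}. Lemma~\ref{lem:transfer} with $\Psi=\Delta$, together with Corollary~\ref{cor:delta}, gives~\eqref{eq:main1}. Next let $\Psi(k)=\nabla(k)$ for rich $k$, and $\Psi(k)=0$ otherwise. Richness does not involve the primes above $y$, so Lemma~\ref{lem:transfer} applies again. By Lemma~\ref{lem:cancel} and Corollary~\ref{cor:delta},
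\[
\sum_{a\in\cS(1,y)}\frac{\Psi(a)}a
=\sum_{a_1\in\cS(1,P)}\frac{\|\nu_{a_1}*K'\|_1}{a_1}\sum_{\substack{a_2\in\cS(P,y)\\ a_2\text{ rich}}}\frac{\Delta(a_2)}{a_2}
\ll L^{\frac{23}{120}+\frac45+\eps}=L^{1-\theta+\eps}.
\]
This gives~\eqref{eq:main2}.\qed

\section{Derivation of the equidistribution theorem}

\subsection{Non-divergence}
When $m\asymp N$, the lattice $\Lambda_m$ is the image of $a_{\log N}h_{m\alpha}\Z^d$ under the matrix $\diag(m/N,1,\dots,1)$, which stays in a compact subset of $GL_d(\R)$. So the next lemma controls the cusp excursions in~\eqref{eq:average}.

\begin{lem}\label{lem:nondiv}
For all $M>0$ and $0<R\le1$,
\[
\sum_{\substack{M<m\le2M\\ \lambda_1(\Lambda_m)\le R}}\lambda_1(\Lambda_m)^{-r}\ll NRL^\eps+N^{1-\eta/4}.
\]
\end{lem}

\begin{proof}
Let $\lambda_1(\Lambda)\le s\le1$. The number of $m\in(M,2M]$ with $\lambda_1(\Lambda_m)\le s$ is at most the sum of $\Delta(k(v))$ over $v\in\Lambda$ with $0<|v|\le s$. If $s\ge N^{-\eta/2}$, this is $O(Ns^dL^\eps)$ by~\eqref{eq:main1}. If $s<N^{-\eta/2}$, then~\eqref{eq:points} and~\eqref{eq:H} show that there are $O(s^rN^{1-\eta/2})$ such vectors, and each has $\Delta(k(v))\le\tau(k(v))\ll N^{\eta/8}$. Multiply by $s^{-r}$ and sum over the $O(L)$ values $s=2^{-i}R\ge\lambda_1(\Lambda)$ with $i\ge0$.
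\end{proof}

\subsection{Lowering the divisor}

\begin{prop}\label{prop:smooth}
Let $-\log L\le u_0\le T$, and let $F(u,v)$ be a $C^2$ function on $\R\times\R^d$ supported in $[u_0,u_0+1]\times[L^{-1},T]\times[-T,T]^r$. Then
\[
\sum_{v\in\Lambda}\ \sum_{m\mid k(v)}F\Bigl(\log\frac mN,v\Bigr)=N\iint F\,du\,dv+O\bigl(\|F\|_{C^2}NL^{-\theta/d+\eps}\bigr).
\]
\end{prop}

\begin{proof}
Normalize so that $\|F\|_{C^2}=1$, and put
\[
S(t)=\sum_{v\in\Lambda}\ \sum_{m\mid k(v)}F\Bigl(\log\frac mN+t,v\Bigr),\qquad t_1=\max(0,u_0+\theta\log L).
\]
We evaluate $S(t_1)$, and then compare it with $S(0)$.

\emph{The sum $S(t_1)$.} Here $m$ runs over an interval $[M,eM]$ with $N/L\le M\le NL^{-\theta}$. Sum first over $v\in\Lambda_m$, using~\eqref{eq:riemann}. The main terms give
\[
\sum_m\frac Nm\int F\Bigl(\log\frac mN+t_1,v\Bigr)dv=N\iint F\,du\,dv+O(L).
\]
Since $\lambda_1(\Lambda_m)\le(m/N)^{1/d}\ll L^{-\theta/d}$, Lemma~\ref{lem:nondiv} bounds the sum of the error terms by $O(NL^{-\theta/d+\eps})$. We may now assume that $t_1>0$. Write $S=S_1+S_2$, where $S_1$ contains the terms in which $k(v)$ is rich.

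\emph{The rich terms.} Differentiate in $t$, and apply~\eqref{eq:nabla} for each $v$ to the function $g(u)=F(u-\log N+t,v)$. By~\eqref{eq:main2} we get $S_1'(t)\ll NL^{-\theta+\eps}$ for every $t$. Since $t_1\ll\log L$,
\[
S_1(0)-S_1(t_1)\ll NL^{-\theta+\eps}.
\]

\emph{The other terms.} Let $0\le t\le t_1$, and consider a nonzero term of $S_2(t)$. It has $NL^{-\theta}\le m\ll N$. The complementary divisor $n=k(v)/m$ therefore satisfies $N/L\ll n\ll NL^{\theta}$. One of $m,n$ is poor; call it $b$. Then $v\in\Lambda_b$, and the pair $(b,v)$ leaves at most two choices for $m$. By~\eqref{eq:points},
\[
S_2(t)\ll\sum_{\substack{N/L\ll b\ll NL^\theta\\ b\text{ poor}}}\Bigl(\frac Nb+1+\lambda_1(\Lambda_b)^{-r}\Bigr).
\]
Split the range into $O(\log L)$ intervals $(M,2M]$. By~\eqref{eq:poor}, each contains $O(ML^{-2\theta})=O(NL^{-\theta})$ poor integers. On each interval, the terms $N/b+1$ thus contribute $O(NL^{-\theta})$. For the last term put $R=L^{-\theta/d}$. The integers $b$ with $\lambda_1(\Lambda_b)>R$ contribute $O(NL^{-\theta}R^{-r})=O(NR)$. The others contribute $O(NRL^\eps)$ by Lemma~\ref{lem:nondiv}. Hence $S_2(t)\ll NL^{-\theta/d+\eps}$. We use this for $t=0$ and $t=t_1$, and the proposition follows.
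\end{proof}

\subsection{Main proof of the equidistribution theorem}
Define a measure on $(0,\infty)^2\times\R^r$ by
\[
\mu_{N,\alpha}=\frac1N\sum_{m,n\ge1}\ \sum_{c\in\Z^r}\delta_{(m/N,\ n/N,\ N^{1/r}(mn\alpha+c))}.
\]

\begin{prop}\label{prop:count}
Assume~\eqref{eq:H}. For every convex $\Omega\subset(0,T]^2\times[-T,T]^r$,
\[
\mu_{N,\alpha}(\Omega)=\vol(\Omega)+O(L^{-\gamma}).
\]
\end{prop}

\begin{proof}
Denote the coordinates by $(x_1,x_2,z)$. The substitution $u=\log x_1$, $v=(x_1x_2,z)$ preserves volume. It carries the atoms of $\mu_{N,\alpha}$ to the points $(\log(m/N),v)$ with $v\in\Lambda$, $v_0>0$ and $m\mid k(v)$. Put $\xi=L^{-\theta/(5d)}$ and $\Omega'=\Omega\cap\{x_1,x_2\ge2\xi\}$.

On $\Omega\setminus\Omega'$ we have $v_0\le2T\xi$. If $s/2<v_0\le s$, then $sN/(2T)\le m\le TN$, which leaves $O(\Delta(k(v))\log(2/s))$ choices for $m$. For $s\ge N^{-\eta/2}$, the atoms in this range have total mass $O(s\log(2/s)L^\eps)$ by~\eqref{eq:main1}. The atoms with $v_0\le N^{-\eta/2}$ have mass $O(N^{-\eta/4})$, by~\eqref{eq:level} and the divisor bound. Summing over dyadic $s$ gives $\mu_{N,\alpha}(\Omega\setminus\Omega')\ll\xi L^\eps$.

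Since $\Omega'$ is convex, there are smooth functions $\chi_-\le1_{\Omega'}\le\chi_+$, supported in the $\xi$-neighborhood of $\Omega'$, with $C^2$ norm $O(\xi^{-2})$ and integral $\vol(\Omega)+O(\xi)$. In the coordinates $(u,v)$ their $C^2$ norm is $O(\xi^{-4})$, and on their support $u\ge\log\xi$ and $v_0\ge\xi^2$. A partition of unity in $u$ splits each of them into $O(\log L)$ functions to which Proposition~\ref{prop:smooth} applies, with $(T+1)^2$ in place of $T$. The total error is
\[
\ll\xi L^\eps+\xi^{-4}L^{-\theta/d+\eps}\ll L^{-1/(600d)+\eps}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:siegel}]
The vectors of $a_{\log N}h_{m\alpha}\Z^d$ are $(n/N,N^{1/r}(mn\alpha+c))$. For large $N$, the nonzero ones with $n=0$ lie outside the support of $f=1_\cU$. Hence
\[
A_N\widetilde f=\mu_{N,\alpha}\bigl((0,1]\times\cU^+\bigr)+\mu_{N,\alpha}\bigl((0,1]\times(-\cU)^+\bigr),
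\]
where $+$ denotes the part with positive first coordinate. Now apply Proposition~\ref{prop:count}.
\end{proof}

\section{Some applications}

\subsection{Pair correlation under diophantine conditions}\label{sec:reduction}
The substitution $m=i-j$, $n=i+j$ identifies the pairs $1\le j<i\le N$ with the pairs $m\equiv n\pmod2$ for which $(m/N,n/N)$ lies in the triangle
\[
\mathcal T=\{0<x_1<x_2,\ x_1+x_2\le2\}.
\]
This triangle has area $1$, and $i^2-j^2=mn$. The parity condition has indicator function
\[
1-1_{2\mid m}-1_{2\mid n}+2\cdot1_{2\mid m}1_{2\mid n}.
\]
Put $\Omega_{ab}=\{(x_1,x_2,z):(ax_1,bx_2)\in\mathcal T,\ z\in\cU\}$, a convex set of volume $\vol(\cU)/(ab)$. The terms of $R_N(\cU)$ with $i>j$ add up to
\begin{equation}\label{eq:reduction}
\mu_{N,\alpha}(\Omega_{11})-\mu_{N,2\alpha}(\Omega_{21})-\mu_{N,2\alpha}(\Omega_{12})+2\mu_{N,4\alpha}(\Omega_{22}).
\end{equation}
The same combination of volumes equals $\frac12\vol(\cU)$. The terms with $i<j$ are obtained by replacing $\cU$ with $-\cU$. If $\alpha$ is diophantine, then so are $2\alpha$ and $4\alpha$. Proposition~\ref{prop:count} therefore gives the estimate in Theorem~\ref{thm:rate}, with a constant that is effective in terms of $\cU$ and the numbers $c_0,\kappa$ of Definition~\ref{def:dioph}.

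\subsection{Sufficiency of the criterion}
Let $r=1$ and assume~\eqref{eq:criterion}. Then $\alpha$ is irrational. Since $\rho(q)\le\rho(2q)$, the numbers $2\alpha$ and $4\alpha$ also satisfy~\eqref{eq:criterion}. In view of~\eqref{eq:reduction}, it suffices to show that $\mu_{N,\alpha}(\Omega)\to\vol(\Omega)$ for bounded convex $\Omega$.

Take $\eta=1/20$. Proposition~\ref{prop:count} covers the values of $N$ which satisfy~\eqref{eq:H}, so we let $N\to\infty$ through the other values. At these scales $\alpha$ is very close to a rational, and, as in~\cite{rsz,heath-brown}, one can use complete exponential sums. By approximation it is enough to prove, for fixed $x_1,x_2>0$ and $f\in C_c^\infty(\R)$, that
\begin{equation}\label{eq:goal}
\Sigma:=\sum_{m\le x_1N}\ \sum_{n\le x_2N}\ \sum_{c\in\Z}f\bigl(N(mn\alpha+c)\bigr)=Nx_1x_2\int f+o(N).
\end{equation}
Implied constants may now depend on $x_1,x_2,f$. We write $(m,q)$ for $\gcd(m,q)$ when it occurs as a number.

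A shortest vector of $\Lambda$ gives coprime integers $p,q$ with
\[
\alpha=\frac pq+\beta,\qquad 1\le q\le N^{1+\eta},\qquad |q\beta|\le N^{-2+\eta}.
\]
Here $q\to\infty$ with $N$. By~\eqref{eq:criterion},
\[
\delta:=\frac{\rho(q)}{q|\beta|^{1/3}}\longrightarrow0 .
\]
In particular $|q\beta|\ge q^{-2}$, whence $q\ge N^{1-\eta/2}$ and $N^3|\beta|\le N^{3\eta/2}$. Setting $j=pmn+qc$, we have $\Sigma=\sum_j\Sigma_j$, where
\[
\Sigma_j=\sum_{\substack{m\le x_1N,\ n\le x_2N\\ pmn\equiv j\ (q)}}W_j(m,n),\qquad W_j(s,t)=f\bigl(N(j/q+\beta st)\bigr).
\]
Only $|j|\ll N^\eta$ can contribute. Let $I_j$ be the integral of $W_j$ over $[0,x_1N]\times[0,x_2N]$. By orthogonality, the solutions of $pmn\equiv j\pmod q$ have density
\[
\sigma(j)=\frac1{q^2}\sum_{l\bmod q}(l,q)\,e(lj/q)
\]
in $\Z^2$. Note that $\sigma(0)=\rho(q)/q$. Also, for every decreasing function $w\ge0$,
\begin{equation}\label{eq:gcd}
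\sum_{l\ge1}(l,q)w(l)=\sum_{b\mid q}\varphi(b)\sum_{i\ge1}w(bi)\le\rho(q)\int_0^\infty w .
\end{equation}

\emph{The terms $j\ne0$.} We claim that for $0<|j|\ll N^\eta$ and $0\le s,t\ll N$,
\begin{equation}\label{eq:hyperbola}
\#\{m\le s,\ n\le t:\ pmn\equiv j\ (q)\}=\sigma(j)st+O\bigl(N^{1/2+4\eta}\bigr).
\end{equation}
Group the solutions by $b=(m,q)$, which must divide $j$. With $m=bm'$ and $q=bq'$, the conditions become $(m',q')=1$ and $m'n\equiv a\pmod{q'}$, for a residue $a$ with $(a,q')\le|j|$. Cut the range of the pair $m',n$ into $O(N^{2\eta})$ rectangles with sides at most $q'$. In each rectangle we complete the sum and use Weil's bound for Kloosterman sums~\cite[Corollary 11.12]{ik},
\[
\Bigl|\sum_{\substack{x\bmod q'\\ (x,q')=1}}e\Bigl(\frac{l_1x+l_2\bar x}{q'}\Bigr)\Bigr|\le\tau(q')\,(l_1,l_2,q')^{1/2}\,(q')^{1/2}.
\]
The count in a rectangle is its area times $\varphi(q')/(q')^2$, with an error
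\[
\ll1+\tau(q')(q')^{1/2}\sum_{0<\max(|l_1|,|l_2|)\le q'/2}\frac{(l_1,al_2,q')^{1/2}}{(1+|l_1|)(1+|l_2|)}\ll|j|^{1/2}q^{1/2+\eps}.
\]
Summing over the rectangles and over $b$ proves~\eqref{eq:hyperbola}. Partial summation in both variables costs a factor $O((1+N^3|\beta|)^2)=O(N^{3\eta})$. Therefore
\[
\sum_{j\ne0}\bigl|\Sigma_j-\sigma(j)I_j\bigr|\ll N^{1/2+8\eta}=N^{9/10}.
\]

\emph{The term $j=0$.} Since $f$ has compact support, $W_0(s,t)\ll(N|\beta|st)^{-1/3}$. For given $m$, the variable $n$ runs over multiples of $q/(m,q)$. By~\eqref{eq:gcd},
\[
\Sigma_0\ll(N|\beta|)^{-1/3}\sum_{m\le x_1N}m^{-1/3}\,\frac{(m,q)}q\,N^{2/3}\ll\delta N .
\]
The same bound for $W_0$ gives $\sigma(0)I_0\ll\delta N$.

\emph{The main term.} Let $\widehat f(\xi)=\int f(z)e(-\xi z)\,dz$. Poisson summation in $j$ gives
\[
\sum_{j\in\Z}\sigma(j)I_j=\frac1{qN}\sum_{l\in\Z}(l,q)\,\widehat f\Bigl(\frac lN\Bigr)\int_0^{x_1N}\!\!\int_0^{x_2N}e(l\beta st)\,dt\,ds .
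\]
The term $l=0$ is $Nx_1x_2\int f$. For $l\ne0$ the inner integral is $\ll\min(N,|l\beta s|^{-1})\le N^{2/3}|l\beta s|^{-1/3}$, so the double integral is $O(N^{4/3}|l\beta|^{-1/3})$. By~\eqref{eq:gcd} with $w(l)=l^{-1/3}(1+l/N)^{-2}$, these terms contribute $O(\delta N)$.

Together, the three estimates prove~\eqref{eq:goal}. Thus~\eqref{eq:criterion} implies Poisson pair correlation.

\subsection{Necessity of the criterion}
Suppose that the pair correlation is Poisson but~\eqref{eq:criterion} fails. Then there are a constant $C$ and infinitely many $q$ with
\[
\alpha=\frac pq+\beta,\qquad|\beta|\le\Bigl(\frac{C\rho(q)}q\Bigr)^3 .
\]
The fractions need not be reduced. After passing to a subsequence, we are in one of two cases.

\emph{Case 1: $\rho(q)$ is bounded.} Choose a constant $B$ with $q^2\|q\alpha\|\le B^2/8$, and let $N=\lfloor q/B\rfloor$. Put $G(l)=\sum_{n\le N}e(l\alpha n^2)$. Every term of $G(q)$ has real part at least $1/\sqrt2$, so $|G(q)|^2\ge N^2/2$. The function
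\[
f(z)=\tfrac14\max(0,1-|z|/4)\,e(Bz)
\]
has $\widehat f\ge0$ and $\widehat f(B)=1$. By Poisson summation,
\[
\int f\,dR_N+f(0)=\frac1{N^2}\sum_{l\in\Z}\widehat f\Bigl(\frac lN\Bigr)|G(l)|^2\ge\widehat f(0)+\frac12\widehat f\Bigl(\frac qN\Bigr).
\]
The left side tends to $\widehat f(0)+\frac14$ and the right side to $\widehat f(0)+\frac12$, a contradiction.

\emph{Case 2: $\rho=\rho(q)\to\infty$.} Fix a small $\xi>0$, and put $M=\lfloor\xi q/\rho\rfloor$ and $N=2M$. Let $t$ be the number of divisors of $q$ below $q/M$, which is also the number of divisors above $M$. Since $\rho\ge(3/2)^{\omega(q)}$,
\[
t\le\Bigl(\frac qM\Bigr)^{1/2}\sum_{b\mid q}b^{-1/2}\ll_\xi\rho^{1/2}(3/2)^{\omega(q)/4}\le\rho^{3/4}.
\]
We have
\[
\sum_{m\le M}(m,q)=\sum_{b\mid q}\varphi(b)\Bigl\lfloor\frac Mb\Bigr\rfloor\ge\frac M2(\rho-t),
\]
and the terms with $(m,q)<q/M$ contribute at most $Mt$ to the left side. Hence the number of pairs $m,n\le M$ with $q\mid mn$ is
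\[
\sum_{m\le M}\Bigl\lfloor\frac{M(m,q)}q\Bigr\rfloor\ge\frac{M^2}{4q}(\rho-3t)=\Bigl(\frac\xi8+o(1)\Bigr)N .
\]
At most $M/\sqrt q$ of them have $m=n$. The others give equally many ordered pairs $1\le i\ne j\le N$ with $\{i,j\}=\{m+n,|m-n|\}$, and these satisfy
\[
\|\alpha(i^2-j^2)\|\le4mn|\beta|\le\frac{s}{N},\qquad s=(2C\xi)^3 .
\]
The Poisson property now forces $\xi/8\le2s=16C^3\xi^3$, which is false for small $\xi$. This completes the proof of Theorem~\ref{thm:main}.\qed

\begin{ex}
The factor $\rho(q)^3$ in~\eqref{eq:criterion} cannot be dropped. Fix $c>0$, take $n_1$ large, and put
\[
n_{j+1}=3n_j-\lfloor c\log_2n_j\rfloor,\qquad q_j=2^{n_j},\qquad\alpha=\sum_{j\ge1}q_j^{-1}.
\]
Then $q_j^2\|q_j\alpha\|\asymp n_j^c$ and $\rho(q_j)=1+n_j/2$. If $p/q$ is not a partial sum, compare it with the $j$th partial sum, for the least $j$ with $q_{j+1}\ge4qq_j$. This gives $|\alpha-p/q|\ge1/(2qq_j)\ge q^{-5/2-o(1)}$. Moreover $\rho(bq_j)\le b\rho(q_j)$ for all $b\ge1$, so only the denominators $q_j$ matter in~\eqref{eq:criterion}. Thus $q^2\|q\alpha\|\to\infty$ for every $c>0$, while the pair correlation is Poisson exactly when $c>3$.
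\end{ex}

\subsection{Vectors defined over number fields}
It remains to check the last assertions of Theorem~\ref{thm:rate}. Let $1,\alpha_1,\dots,\alpha_r$ be real algebraic numbers, linearly independent over $\mathbb Q$. By the theorems of Roth and Schmidt~\cite[Chapter VI]{schmidt}, $\|q\alpha\|\gg_\eps q^{-1/r-\eps}$. Since $1/r<2/(2r-1)$, the vector $\alpha$ is diophantine.

This is the only ineffective input. If $1,\alpha_1,\dots,\alpha_r$ form a basis of a number field, then $\|q\alpha\|\gg q^{-1/r}$ with an effective constant, by Perron's theorem~\cite[Chapter II]{schmidt}. If $\alpha$ is a real cubic irrational, Fel'dman's improvement of Liouville's inequality~\cite{feldman} gives effective $c_0>0$ and $\kappa<2$ with $\|q\alpha\|\ge c_0q^{-\kappa}$. In both cases the constant obtained in \S\ref{sec:reduction} is effective.\qed

\end{document}
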